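\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DL}{\Delta_{\mathrm{L}}}
\newcommand{\DT}{\Delta_{\mathrm{T}}}
\newcommand{\DLP}{\Delta_{\mathrm{LP}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Sharpness of the Minkowski-Hlawka Exponent]{Sharpness of the Minkowski-Hlawka Exponent for Convex Bodies via Random Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

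\begin{abstract}
The Minkowski-Hlawka theorem gives every centrally symmetric convex body in $\R^d$ a lattice packing of density at least $2^{-d}$.
We prove that this exponential rate is optimal.
There are symmetric convex bodies that contain the unit ball, have $1+o(1)$ times its volume, and have lattice packing density $2^{-d+O(\sqrt{d\log d})}$.
Random polytopes also attain the rate $2^{-d+o(d)}$, and without the symmetry assumption the smallest lattice packing density is $4^{-d+o(d)}$.
The proof reduces the space of lattices to finitely many types and then samples Minkowski's convex body theorem at polynomially many points.
We give dual bounds showing that the Cohn-Elkies linear program misses the lattice packing density of our nearly spherical bodies by an exponential factor.
Finally, we construct symmetric convex bodies whose translative packings beat all lattice packings by a factor of $2^{d-o(d)}$, the largest rate possible.
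\end{abstract}

\maketitle

\section{Introduction}
The packing problem for a convex body $K\subset\R^d$ asks what proportion of space can be filled by translates of $K$ with disjoint interiors.
We write $\DT(K)$ for the answer, and $\DL(K)$ for the answer when the translation vectors must form a lattice.
The case of a ball is the sphere packing problem.
The basic lower bound is the theorem of Minkowski and Hlawka \cite{hlawka}, proven in 1943, that $\DL(K)\geq 2^{-d}$ for every centrally symmetric $K$.
Together with an inequality of Rogers and Shephard \cite{rogersshephard}, it gives $\DL(K)\geq 4^{-d}$ for every $K$.
The improvements since then have been polynomial.
Schmidt \cite{schmidt} gained a factor of order $d$ for all bodies.
For the ball, Klartag \cite{klartag} gained a factor of order $d^2$, which was raised to $d^2\log\log d$ in infinitely many dimensions by Abuya, Gargava, and Zhao \cite{agz} and in all large dimensions by Gargava, Gr\"obner, and Simkin \cite{ggs}.

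The strongest general upper bounds come from linear programming.
The program of Cohn and Elkies \cite{cohnelkies} solves the sphere packing problem in dimensions 8 and 24 \cite{viazovska,ckmrv}.
In high dimensions, its value for the ball was shown in 2026 to be $2^{-(0.6044\ldots+o(1))d}$ \cite{openai}, improving the exponent $0.5990\ldots$ of Kabatiansky and Levenshtein \cite{kl}.
In many fixed dimensions, the dual bounds of Cohn and Triantafillou \cite{cohntriantafillou} and of Li \cite{li} prove that the program stays well above the best known packings.
Refinements of the program, some of them specific to lattices, narrow this gap in individual dimensions \cite{cdls,zubrilina}.

None of these results says where the truth lies in the exponential gap between the Minkowski-Hlawka bound and the linear programming bound; see \cite{vgt} for a recent discussion in the case of the ball.
It has not even been known whether $2^{-d}$ is the correct rate for \emph{any} sequence of symmetric convex bodies, or whether instead the Minkowski-Hlawka theorem can be improved exponentially for all of them at once.
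We refer to \cite{rogers,gruber} for background on this classical question.
To our knowledge, no symmetric convex bodies were known to satisfy an upper bound exponentially smaller than the one for the ball.

We settle this question by proving that
\[ \inf_{K=-K}\DL(K)=2^{-d+O(\sqrt{d\log d})} \qquad\text{and}\qquad \inf_K \DL(K)=4^{-d+o(d)}, \]
where $K$ ranges over convex bodies in $\R^d$.
The first rate is attained by bodies that contain the unit ball and exceed it in volume by a factor of only $1+O(d^{-2})$.
The phenomenon is not confined to special examples.
Random symmetric polytopes have lattice packing density $2^{-d+o(d)}$ over a wide range of vertex numbers, and every convex body can be enlarged by a factor of $e^{o(d)}$ in volume to one for which the Minkowski-Hlawka bound is sharp up to $e^{o(d)}$.
As a consequence, the constant 2 in Butler's theorem on simultaneous packing and covering \cite{butler} is also optimal.
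We do not determine the rate for the ball itself.

The method is as follows.
Minkowski's convex body theorem says that if $D$ is a symmetric convex body, then every lattice of determinant less than $\vol(D)$ has a nonzero point in $D+D$.
We show that, at a polynomial cost in the determinant and after dilating $D$ by $1+1/d$, one of the two summands can be replaced by just $d^2$ random points of $D$, and that the same points work for all lattices.
The convex hull $P$ of so few points is very thin.
Thus $D+P$ is a convex body with nearly the volume of $D$ that obstructs lattices nearly as well as $2D$ does, which accounts for the whole factor $2^d$.
Playing a random polytope against a finite net is an idea that goes back to Gluskin's work on the Banach-Mazur distance \cite{gluskin}, and balls with random spikes were used by Nasz\'odi \cite{naszodi} for the illumination problem.
Kallus \cite{kallus} showed that small perturbations can lower the lattice packing density of the ball in dimensions 4 through 8 and 24.

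This argument uses the fact that there are few lattices, which the Cohn-Elkies program cannot detect.
Following Li's strategy of mapping the feasible points of one linear program to those of another \cite{li}, we prove that the linear programming bound for our nearly spherical bodies has the same exponential rate as for the ball.
It therefore exceeds their lattice packing density by a factor of $2^{(0.3955\ldots+o(1))d}$.
Starting from a cube, we obtain a larger gap that is realized by actual packings: there are symmetric convex bodies with
\[ \DL(K)=2^{-d+o(d)} \qquad\text{and}\qquad \DT(K)=2^{-o(d)}. \]
Rogers \cite{rogers} conjectured that $\DT(K)>\DL(K)$ for some convex bodies in high dimensions.
The ratio of these two densities never exceeds $2^d$, so our examples determine its largest possible exponential rate.

Section~\ref{section: preliminaries} fixes notation and recalls the classical bounds.
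In Section~\ref{section: types} we divide lattices into finitely many types, and in Section~\ref{section: sampling} we prove the main tool, Theorem~\ref{theorem: sampling}.
We apply it to bodies close to the ball in Section~\ref{section: ball}, to random polytopes in Section~\ref{section: random}, and to arbitrary convex bodies in Section~\ref{section: general}.
Section~\ref{section: dual} contains the dual bounds, and Section~\ref{section: cube} separates lattice packings from translative packings.
Section~\ref{section: conclusion} lists the questions that remain.

\section{Packings of convex bodies and the Cohn-Elkies linear program}\label{section: preliminaries}
A \emph{convex body} is a compact convex subset of $\R^d$ with nonempty interior, and it is \emph{symmetric} if $K=-K$.
We write $B$ for the closed Euclidean unit ball and $h_K(y)=\max_{x\in K}\langle x,y\rangle$ for the support function of a compact convex set.
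Lattices in $\R^d$ have full rank, logarithms are natural, and implied constants are absolute.

Let $D$ be a symmetric convex body.
A set $X\subset\R^d$ is \emph{admissible} for $D$ if no difference of two distinct points of $X$ lies in the interior $\inte D$.
Let $\nu(D)$ be the supremum of the upper density
\[ \limsup_{R\to\infty}\frac{|X\cap RB|}{\vol(RB)} \]
over admissible sets $X$, and let the \emph{critical determinant} $\crit(D)$ be the infimum of $\det\Lambda$ over admissible lattices $\Lambda$.
Both $1/\nu(D)$ and $\crit(D)$ weakly increase with $D$, and are multiplied by $c^d$ when $D$ is dilated by $c>0$.
The translates $x+K$ for $x\in X$ have disjoint interiors exactly when $X$ is admissible for $K-K$.
Hence
\[ \DT(K)=\vol(K)\,\nu(K-K) \qquad\text{and}\qquad \DL(K)=\frac{\vol(K)}{\crit(K-K)}. \]
The sphere packing density is $\Delta_d=\DT(B)$.

\begin{theorem}[Minkowski; Hlawka \cite{hlawka}]\label{theorem: MH}
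Every symmetric convex body $D\subset\R^d$ satisfies
\[ 2^{-d}\vol(D)\leq\frac{1}{\nu(D)}\leq\crit(D)\leq\vol(D). \]
\end{theorem}
The first inequality says that a packing by translates of $D/2$ has density at most 1, and the last is the Minkowski-Hlawka theorem.
For any convex body $K$, we obtain
\begin{equation}\label{eq: classical}
\frac{\vol(K)}{\vol(K-K)}\leq\DL(K)\leq\DT(K)\leq 2^d\frac{\vol(K)}{\vol(K-K)}.
\end{equation}
The left side equals $2^{-d}$ when $K$ is symmetric.
In general it is at least $\binom{2d}{d}^{-1}$, with equality for simplices \cite{rogersshephard}.

With the Fourier transform $\widehat f(y)=\int_{\R^d}f(x)e^{-2\pi i\langle x,y\rangle}\,dx$, the linear program for a general body reads as follows.
\begin{problem}\label{problem: LP}
For a symmetric convex body $D\subset\R^d$, the \emph{Cohn-Elkies linear program} is
\begin{align*}
\text{minimize}\quad & f(0)\\
\text{over all}\quad & \text{even, continuous } f:\R^d\to\R \text{ with } f \text{ and } \widehat f \text{ integrable}\\
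\text{such that}\quad & \widehat f(0)\geq 1\\
& f(x)\leq 0 \quad\text{for all } x\notin\inte D\\
& \widehat f(y)\geq 0 \quad\text{for all } y.
\end{align*}
\end{problem}
We call its feasible points \emph{auxiliary functions} for $D$, and denote the infimum by $\lp(D)$.
This quantity has the same monotonicity and scaling as $\nu(D)$.
Cohn and Elkies \cite[Appendix B]{cohnelkies} proved that $\nu(D)\leq\lp(D)$, under decay hypotheses that can be removed as in \cite[\S 9]{cohnkumar}.
Thus the \emph{linear programming bound}
\[ \DLP(K)=\vol(K)\lp(K-K) \]
satisfies $\DL(K)\leq\DT(K)\leq\DLP(K)$.

\section{A discrete reduction for the space of lattices}\label{section: types}
We will need a union bound over all lattices admissible for a given body.
The next lemma makes this possible by showing that their short vectors fall into a limited number of approximate patterns.
Let $\|\cdot\|$ denote the norm whose unit ball is $D$.

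\begin{lemma}\label{lemma: types}
Let $D\subset\R^d$ be a symmetric convex body.
The lattices admissible for $D$ can be partitioned into at most $(4d)^{4d^2}$ classes, called types, with the following property.
If $\Lambda$ and $\Lambda'$ have the same type, then for every nonzero $y\in\Lambda\cap 2D$ there is a nonzero $y'\in\Lambda'$ with $\|y-y'\|<1/d$.
\end{lemma}
\begin{proof}
Fix a maximal set $\mathcal N\subset 2D$ whose points have pairwise distances at least $1/(3d^2)$ in the norm $\|\cdot\|$.
Every point of $2D$ is within $1/(3d^2)$ of $\mathcal N$.
The translates of $D/(6d^2)$ centered on $\mathcal N$ have disjoint interiors and lie in $(2+1/(6d^2))D$, so
\[ |\mathcal N|\leq(12d^2+1)^d. \]

Let $\Lambda$ be admissible for $D$, and let $k$ be the dimension of the span of the finite set $\Lambda\cap 2D$.
The lattices with $k=0$ form one type, for which there is nothing to prove.
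If $k\geq1$, choose $b_1,\dots,b_k\in\Lambda\cap 2D$ spanning a parallelepiped of the largest possible $k$-dimensional volume.
By Cramer's rule and maximality, every $y\in\Lambda\cap 2D$ can be written as
\begin{equation}\label{eq: coefficients}
y=c_1b_1+\cdots+c_kb_k \qquad\text{with } |c_j|\leq 1 \text{ for all } j.
\end{equation}
The $c_j$ need not be integers, so we also record the lattice
\[ \Gamma=\{c\in\R^k : c_1b_1+\cdots+c_kb_k\in\Lambda\}\supseteq\Z^k. \]
The \emph{type} of $\Lambda$ consists of $k$, the lattice $\Gamma$, and for each $j$ a chosen point of $\mathcal N$ within $1/(3d^2)$ of $b_j$.

Suppose $\Lambda'$ has the same type, with chosen vectors $b_1',\dots,b_k'$.
Given a nonzero $y$ as in \eqref{eq: coefficients}, put $y'=\sum_j c_jb_j'$.
Then $y'\in\Lambda'$ because $c\in\Gamma$, and $y'\neq0$ because the $b_j'$ are linearly independent.
Moreover,
\[ \|y-y'\|\leq\sum_{j=1}^k\|b_j-b_j'\|\leq\frac{2k}{3d^2}<\frac1d. \]

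It remains to count the possibilities for $\Gamma$.
The index $[\Gamma:\Z^k]$ is the number of points of $\Gamma$ in $[-1/2,1/2)^k$, and these correspond to distinct points of $\Lambda\cap dD$.
The translates of $D/2$ centered on $\Lambda\cap dD$ have disjoint interiors and lie in $(d+1/2)D$.
Hence the index is at most $q=(2d+1)^d$.

The lattice $\Gamma$ is determined by its dual, which is a sublattice of $\Z^k$ of the same index.
By Hermite normal form, such a sublattice is generated by the rows of a triangular integer matrix with positive diagonal entries $a_1,\dots,a_k$, whose product is the index, and with the other entries of column $j$ in $[0,a_j)$.
There are at most $q^k$ choices for the diagonal, and then at most $(a_1\cdots a_k)^{k-1}\leq q^k$ choices for the other entries.
So there are at most $q^{2d}$ possibilities for $\Gamma$, and the number of types is at most
\[ (d+1)(2d+1)^{2d^2}(12d^2+1)^{d^2}\leq(2\cdot 9d^2\cdot 13d^2)^{d^2}\leq(4d)^{4d^2}. \qedhere \]
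\end{proof}

\section{A sampled form of Minkowski's theorem}\label{section: sampling}
Minkowski's theorem can be written as $\crit(D+D)\geq\vol(D)$.
We now replace the second summand by the convex hull of a random sample.
The reader may take $A=D$ until Section~\ref{section: general}.

\begin{theorem}\label{theorem: sampling}
Let $D\subset\R^d$ be a symmetric convex body, and let $A\subseteq D$ be a measurable set of positive volume.
Let $u_1,\dots,u_N$ be independent uniformly random points of $A$, and let $P=\conv\{\pm u_1,\dots,\pm u_N\}$.
With probability at least $1-(4d)^{-d^2}$,
\[ \crit\left(\left(1+\frac1d\right)D+P\right)\geq(4d)^{-5d^2/N}\vol(A). \]
\end{theorem}
\begin{proof}
Put $\theta=(4d)^{-5d^2/N}$, and call a lattice \emph{dense} if it is admissible for $D$ and has determinant less than $\theta\vol(A)$.
Before sampling, choose a dense representative from each type in Lemma~\ref{lemma: types} that contains a dense lattice.

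For a representative $\Lambda_0$, let
\[ G(\Lambda_0)=\{u\in A : u-y\notin A \text{ for all } y\in\Lambda_0\setminus\{0\}\}. \]
No two distinct points of $G(\Lambda_0)$ are congruent modulo $\Lambda_0$, so
\[ \vol(G(\Lambda_0))\leq\det\Lambda_0<\theta\vol(A). \]
The probability that all of $u_1,\dots,u_N$ lie in $G(\Lambda_0)$ is therefore at most $\theta^N=(4d)^{-5d^2}$.
There are at most $(4d)^{4d^2}$ representatives.
Thus, with probability at least $1-(4d)^{-d^2}$, every representative $\Lambda_0$ has some $u_i\notin G(\Lambda_0)$.
Assume that this event occurs.

Suppose that $\Lambda$ is admissible for $(1+1/d)D+P$ and that $\det\Lambda<\theta\vol(A)$.
Since $0\in P$, the lattice $\Lambda$ is admissible for $D$, so it is dense.
Let $\Lambda_0$ be the representative of its type, and choose $u_i\notin G(\Lambda_0)$.
There is then a nonzero $y\in\Lambda_0$ with $u_i-y\in A\subseteq D$.
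In particular, $\|y-u_i\|\leq1$ and $y\in 2D$.
Lemma~\ref{lemma: types} provides a nonzero $y'\in\Lambda$ with $\|y'-y\|<1/d$, and hence with $\|y'-u_i\|<1+1/d$.
So $y'$ lies in the interior of $(1+1/d)D+P$, a contradiction.
\end{proof}

When $N=d^2$, the loss relative to Minkowski's theorem is the polynomial factor $(4d)^5$.
In each of the next three sections, the remaining task is to show that adding $P$ has little effect on volume.

\section{Lattice packings of bodies close to the ball}\label{section: ball}
We use two standard facts, both of which can be found in \cite{agm}.
Let $\sigma$ be the uniform probability measure on the unit sphere.
Urysohn's inequality states that
\[ \vol(K)\leq\left(\int h_K\,d\sigma\right)^d\vol(B) \]
for every convex body $K$.
The spherical cap estimate states that $\sigma\{v:\langle v,u\rangle>\eta\}\leq e^{-d\eta^2/2}$ for $u\in B$ and $\eta>0$.

\begin{theorem}\label{theorem: ball}
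For all sufficiently large $d$, there is a symmetric convex body $K\subset\R^d$ such that $B\subseteq K\subseteq 2B$,
\[ \vol(K)\leq\left(1+\frac{3}{d^2}\right)\vol(B), \qquad\text{and}\qquad \DL(K)\leq e^{4\sqrt{d\log d}}\,2^{-d}. \]
\end{theorem}
\begin{proof}
Apply Theorem~\ref{theorem: sampling} with $A=D=B$ and $N=d^2$.
We obtain $u_1,\dots,u_N\in B$ such that, with $P=\conv\{\pm u_1,\dots,\pm u_N\}$, the body $W=(1+1/d)B+P$ satisfies
\[ \crit(W)\geq(4d)^{-5}\vol(B). \]
Set
\[ \eta=\sqrt{\frac{10\log d}{d}},\qquad \lambda=1+\frac1d+\eta,\qquad K=\conv\left(B\cup\lambda^{-1}W\right). \]
Since $W\subseteq(2+1/d)B$, we have $B\subseteq K\subseteq 2B$.

The support function of $P$ is $h_P(v)=\max_i|\langle v,u_i\rangle|$, so the cap estimate gives
\begin{equation}\label{eq: thin}
\sigma\{v:h_P(v)>\eta\}\leq 2d^2e^{-d\eta^2/2}=2d^{-3}.
\end{equation}
For a unit vector $v$,
\begin{equation}\label{eq: support}
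h_K(v)=\max\left\{1,\frac{1+1/d+h_P(v)}{1+1/d+\eta}\right\}.
\end{equation}
This equals 1 when $h_P(v)\leq\eta$, and it is always at most 2.
By \eqref{eq: thin} and Urysohn's inequality,
\[ \vol(K)\leq(1+2d^{-3})^d\vol(B)\leq(1+3d^{-2})\vol(B) \]
for large $d$.

Finally, $K-K=2K$ contains $(2/\lambda)W$.
Therefore
\[ \DL(K)\leq\frac{\vol(K)}{(2/\lambda)^d\crit(W)}\leq(1+3d^{-2})(4d)^5\lambda^d\,2^{-d}. \]
As $\lambda^d\leq e^{1+\sqrt{10d\log d}}$ and $\sqrt{10}<4$, the claimed bound holds for large $d$.
\end{proof}

Combining this with the lower bound in \eqref{eq: classical} determines the optimal exponent in the Minkowski-Hlawka theorem for symmetric convex bodies.

\begin{corollary}\label{corollary: symmetric}
The infimum of $\DL(K)$ over symmetric convex bodies $K\subset\R^d$ is $2^{-d+O(\sqrt{d\log d})}$.
\end{corollary}

Replacing $K$ by any symmetric convex body between $K$ and $(1+1/d)K$ changes $\DL(K)$ by a factor of at most $e$.
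The same rate is thus attained by polytopes, and also by smooth, strictly convex bodies.

For a symmetric convex body $K$, let $\gamma(K)$ be the infimum of the numbers $c$ for which there is a lattice $\Lambda$ such that $\Lambda+K$ is a packing and $\Lambda+cK=\R^d$.
Butler \cite{butler} proved that $\gamma(K)\leq 2+o(1)$ as $d\to\infty$, uniformly in $K$.

\begin{corollary}\label{corollary: Butler}
The supremum of $\gamma(K)$ over symmetric convex bodies $K\subset\R^d$ tends to $2$ as $d\to\infty$.
\end{corollary}
\begin{proof}
If $\Lambda+cK=\R^d$, then $c^d\vol(K)\geq\det\Lambda$.
Hence $\gamma(K)\geq\DL(K)^{-1/d}$, which is $2-o(1)$ for the bodies in Theorem~\ref{theorem: ball}.
Butler's theorem supplies the matching upper bound.
\end{proof}

\section{Lattice packings of random polytopes}\label{section: random}
The ball in the previous construction does not have to be added by hand.
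A random polytope already contains a ball of nearly the same volume, on the exponential scale, and its vertices serve as the sample.

\begin{theorem}\label{theorem: random}
Suppose $N=N(d)$ satisfies $N/(d\log d)\to\infty$ and $\log N=o(d)$.
Let $K=\conv\{\pm u_1,\dots,\pm u_N\}$, where the $u_i$ are independent uniformly random points of $B\subset\R^d$.
Then $\DL(K)^{1/d}\to 1/2$ in probability as $d\to\infty$.
\end{theorem}

The inradius and volume estimates in the proof are of a familiar kind; compare \cite{ballpajor}.
We include them because we need their constants to match.
We use the $\eps$-net theorem for half-spaces \cite{behw}, in the following form.
Given a probability measure on $\R^d$ and $p>0$, if $N\geq\max\{d+1,8/p\}$, then the probability that $N$ independent samples miss some half-space of measure at least $p$ is at most
\begin{equation}\label{eq: net}
2\left(\frac{2eN}{d+1}\right)^{d+1}2^{-pN/2}.
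\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem: random}]
By \eqref{eq: classical}, only an upper bound is needed.
Fix $0<\eps<1/2$ and put
\[ r=\sqrt{\frac{2\log(N/d)}{d}}. \]
The hypotheses imply that $r\to0$ and $r\sqrt d\to\infty$.

We first show that, with probability tending to 1,
\begin{equation}\label{eq: inradius}
(1-\eps)rB\subseteq K.
\end{equation}
For a unit vector $v$, the variable $\langle u_1,v\rangle$ has density $c_d(1-x^2)^{(d-1)/2}$ on $[-1,1]$, where $c_d\sim\sqrt{d/(2\pi)}$.
Integrating from $(1-\eps)r$ to $(1-\eps/2)r$, we find that $\langle u_1,v\rangle\geq(1-\eps)r$ with probability at least
\[ \frac{c_d\eps r}{2}\exp\left(-(1+o(1))\left(1-\frac\eps2\right)^2\log\frac Nd\right). \]
For large $d$, this exceeds $p=(d/N)^{1-\eps/2}$.
Since $pN=d(N/d)^{\eps/2}$ grows faster than $d\log(N/d)$, the quantity \eqref{eq: net} tends to 0.
So with probability tending to 1 we have $h_K(v)\geq(1-\eps)r$ for all unit vectors $v$, which is \eqref{eq: inradius}.

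Next we bound the volume.
Let $w=(1+\eps)r\sqrt d$, and let $K^\circ$ be the polar body of $K$, so that
\[ wK^\circ=\{x:|\langle x,u_i\rangle|\leq w \text{ for all } i\}. \]
By \v{S}id\'ak's inequality \cite{sidak}, the standard Gaussian measure of an intersection of symmetric slabs is at least the product of their measures.
The Gaussian measure of $wK^\circ$ is therefore at least $(1-e^{-w^2/2})^N$.
This is $e^{-o(d)}$, because $Ne^{-w^2/2}=d(d/N)^{2\eps+\eps^2}=o(d)$.
The centered ball with the same volume as $wK^\circ$ has at least as much Gaussian measure.
Its radius must be at least $(1-o(1))\sqrt d$, since $c\sqrt d\,B$ has exponentially small Gaussian measure for each fixed $c<1$.
The Blaschke-Santal\'o inequality $\vol(K)\vol(K^\circ)\leq\vol(B)^2$ (see \cite{agm}) now gives
\begin{equation}\label{eq: volume radius}
\vol(K)\leq\bigl((1+o(1))(1+\eps)r\bigr)^d\vol(B).
\end{equation}

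Put $\rho=(1-\eps)(1-r)r/(1+1/d)$, which is at most $r$.
When \eqref{eq: inradius} holds,
\[ \rho\left(\left(1+\frac1d\right)B+K\right)\subseteq(1-r)K+rK=K. \]
By Theorem~\ref{theorem: sampling} with $A=D=B$ and $P=K$, it follows that with probability tending to 1,
\[ \crit(2K)\geq(2\rho)^d(4d)^{-5d^2/N}\vol(B). \]
We have $(4d)^{5d/N}\to1$ by hypothesis.
Together with \eqref{eq: volume radius}, this yields
\[ \DL(K)^{1/d}\leq(1+o(1))\frac{1+\eps}{2(1-\eps)}. \]
Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{Lattice packings near an arbitrary convex body}\label{section: general}
We now start from any convex body, symmetric or not.
In place of Urysohn's inequality we use covering numbers, which are controlled by the following case of Pisier's theorem on regular ellipsoids.

\begin{theorem}[Pisier {\cite[Chapter 7]{pisier}}]\label{theorem: Pisier}
There is an absolute constant $C$ such that every symmetric convex body $D\subset\R^d$ has a centered ellipsoid $E$ with the following property.
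For all $t\geq C$, the body $D$ can be covered by at most $e^{Cd/t}$ translates of $tE$, and $E$ can be covered by at most $e^{Cd/t}$ translates of $tD$.
\end{theorem}

To handle asymmetry, we use a simple version of the convolution argument of Rogers and Shephard \cite{rogersshephard}.

\begin{lemma}\label{lemma: unbalanced}
For every convex body $K\subset\R^d$ and all $a,b>0$,
\[ \vol(aK-bK)\leq\left(\sqrt a+\sqrt b\right)^{2d}\vol(K). \]
\end{lemma}
\begin{proof}
Let $c=\sqrt{ab}$.
If $z=ax-by$ with $x,y\in K$, then $(a+c)K\cap(z+(b+c)K)$ contains $ax+cK$.
Integrating the volume of this intersection over all $z\in\R^d$ gives
\[ c^d\vol(K)\vol(aK-bK)\leq(a+c)^d(b+c)^d\vol(K)^2. \]
The lemma follows because $(a+c)(b+c)/c=a+b+2c$.
\end{proof}

\begin{theorem}\label{theorem: general}
Let $d$ be sufficiently large, and let $K_0\subset\R^d$ be any convex body.
There are points $v_1,\dots,v_{d^2}\in K_0-K_0$ such that the body
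\[ K=K_0+\frac12\conv\{\pm v_1,\dots,\pm v_{d^2}\}\supseteq K_0 \]
satisfies $\vol(K)\leq e^{O(d^{9/10})}\vol(K_0)$ and
\[ \DL(K)\leq e^{O(d^{9/10})}\frac{\vol(K)}{\vol(K-K)}\leq e^{O(d^{9/10})}\frac{\vol(K_0)}{\vol(K_0-K_0)}. \]
\end{theorem}
\begin{proof}
Let $D=K_0-K_0$, let $E$ be the ellipsoid from Theorem~\ref{theorem: Pisier}, and put $t=d^{1/10}$ and $A=D\cap tE$.
By symmetry and the Brunn-Minkowski inequality, $\vol(D\cap(z+tE))$ is largest at $z=0$.
The first covering in Theorem~\ref{theorem: Pisier} therefore shows that
\[ \vol(A)\geq e^{-Cd/t}\vol(D). \]

Choose $u_1,\dots,u_{d^2}\in A$ satisfying the conclusion of Theorem~\ref{theorem: sampling}, and let $P$ be the convex hull of the points $\pm u_i$.
Put $s=1+1/d$ and $v_i=u_i/s$, so that $K=K_0+P/(2s)$ and $K-K=s^{-1}(sD+P)$.
Then
\begin{equation}\label{eq: general crit}
\crit(K-K)\geq s^{-d}(4d)^{-5}\vol(A)\geq e^{-O(d^{9/10})}\vol(D).
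\end{equation}

We cover $P$ using Maurey's empirical method \cite{maurey}.
Any $x\in P$ is the mean of a random vector taking values among the $\pm u_i$, all of which have length at most $t$ in the Euclidean norm with unit ball $E$.
Let $n=\lceil t^8\rceil$.
In this norm, the average of $n$ independent copies of the random vector has expected squared distance at most $t^2/n\leq t^{-6}$ from $x$.
The average takes at most $(2d^2)^n$ values, drawn from a set that does not depend on $x$.
Hence $P$ is covered by $(2d^2)^n$ translates of $t^{-3}E$.
By Theorem~\ref{theorem: Pisier}, each of these is covered by at most $e^{Cd/t}$ translates of $t^{-2}D$.
Since $n\log(2d^2)=O(d^{4/5}\log d)$, we conclude that $P$ is covered by $e^{O(d^{9/10})}$ translates of $t^{-2}D$.

Now $K_0+t^{-2}D=(1+t^{-2})K_0-t^{-2}K_0$.
By Lemma~\ref{lemma: unbalanced}, this set has volume at most
\[ \left(\sqrt{1+t^{-2}}+t^{-1}\right)^{2d}\vol(K_0)\leq e^{2d/t}\vol(K_0). \]
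As $K\subseteq K_0+P$, the covering of $P$ gives $\vol(K)\leq e^{O(d^{9/10})}\vol(K_0)$.
In the same way, $K-K\subseteq D+P$ gives
\[ \vol(K-K)\leq e^{O(d^{9/10})}(1+t^{-2})^d\vol(D)=e^{O(d^{9/10})}\vol(D). \]
Together with \eqref{eq: general crit}, this proves the first bound on $\DL(K)$.
The second follows from the bound on $\vol(K)$ and the inclusion $K-K\supseteq D$.
\end{proof}

\begin{corollary}\label{corollary: general}
The infimum of $\DL(K)$ over all convex bodies $K\subset\R^d$ is $4^{-d+O(d^{9/10})}$.
\end{corollary}
\begin{proof}
By \eqref{eq: classical} and the Rogers-Shephard inequality, $\DL(K)\geq\binom{2d}{d}^{-1}\geq4^{-d}$ for all $K$.
For the upper bound, apply Theorem~\ref{theorem: general} to a simplex $K_0$, which satisfies
\[ \frac{\vol(K_0)}{\vol(K_0-K_0)}=\binom{2d}{d}^{-1}\leq(2d+1)4^{-d}. \qedhere \]
\end{proof}

\section{Dual bounds for bodies close to the ball}\label{section: dual}
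We now show that the Cohn-Elkies linear program cannot prove Theorem~\ref{theorem: ball}.
Li \cite{li} bounds the program from below by restricting an auxiliary function to $\Z^d$ and periodizing it, which produces a feasible point of a finite program.
We instead multiply by the autocorrelation of a periodic set, which produces a feasible point of the program for another body.

\begin{lemma}\label{lemma: reduction}
Let $D,D'\subset\R^d$ be symmetric convex bodies.
Let $\Omega\subseteq\R^d$ be a measurable set of density $\omega>0$ that is periodic under $m\Z^d$ for some $m>0$, and suppose that
\[ (\Omega-\Omega)\cap D'\subseteq\inte D. \]
Then $\lp(D')\geq\omega\lp(D)$ and $\nu(D')\geq\omega\,\nu(D)$.
\end{lemma}
\begin{proof}
Define
\[ \psi(x)=\frac{\vol\left(\Omega\cap(\Omega+x)\cap[0,m]^d\right)}{\omega m^d}. \]
This function is even, continuous, nonnegative, and periodic, and it vanishes outside $\Omega-\Omega$.
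Being a normalized autocorrelation, it has a Fourier series $\sum_{k\in\Z^d}c_ke^{2\pi i\langle k,x\rangle/m}$ with $c_k\geq0$, $c_0=\omega$, and $\sum_kc_k=\psi(0)=1$.

Let $f$ be an auxiliary function for $D'$, and put $g=f\psi/\omega$.
Then $g$ is even, continuous, and integrable, and
\[ \widehat g(y)=\frac1\omega\sum_{k\in\Z^d}c_k\widehat f(y-k/m). \]
So $\widehat g$ is integrable and nonnegative, with $\widehat g(0)\geq\widehat f(0)\geq1$.
Suppose $x\notin\inte D$.
If $x\notin D'$, then $f(x)\leq0$, while if $x\in D'$, then $x\notin\Omega-\Omega$ and $\psi(x)=0$.
In both cases $g(x)\leq0$.
Thus $g$ is an auxiliary function for $D$ with $g(0)=f(0)/\omega$, which proves the first inequality.

If $X$ is admissible for $D$, then $X\cap(\Omega+z)$ is admissible for $D'$ for every $z$.
When $z$ is uniform in $[0,m]^d$, each point of $X$ is retained with probability $\omega$.
The ratios $|X\cap RB|/\vol(RB)$ are bounded for $R\geq1$, so the reverse Fatou lemma shows that the expected upper density of $X\cap(\Omega+z)$ is at least $\omega$ times that of $X$.
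This proves the second inequality.
\end{proof}

\begin{theorem}\label{theorem: dual}
The bodies $K$ constructed in the proof of Theorem~\ref{theorem: ball} satisfy
\[ e^{-O(d^{3/4}(\log d)^{1/4})}\leq\frac{\DLP(K)}{\DLP(B)}\leq1+\frac{3}{d^2}, \]
and the same bounds hold for $\DT(K)/\Delta_d$.
\end{theorem}
\begin{proof}
The upper bounds follow from $B\subseteq K$ and the volume estimate in Theorem~\ref{theorem: ball}.
For the lower bounds, keep $P$ and $\eta$ from the proof of that theorem, and put
\[ R=\eta^{-1/2},\qquad S=\{x\in RB:h_P(x)\leq\sqrt\eta\}. \]
By \eqref{eq: thin}, we have $\vol(S)\geq\frac12\vol(RB)$.
By \eqref{eq: support}, we have $h_K(y)\leq|y|+h_P(y)$ for all $y$.
Hence every $y\in(S-S)\cap K$ satisfies
\[ |y|^2\leq h_K(y)\leq|y|+2\sqrt\eta, \]
and therefore
\begin{equation}\label{eq: cell}
|y|<1+2\sqrt\eta.
\end{equation}

We assemble $\Omega$ from well-separated pieces of translates of $S$, using the standard random partition of space by balls (see, e.g., \cite{ccggp}).
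Fix $m>2R+4$, and let $z_1,z_2,\dots$ be independent uniform points of $\R^d/m\Z^d$.
For $x$ in this torus, let $j(x)$ be the least index such that $x\in z_{j(x)}+(R+2)B$; almost surely it exists for every $x$.
Let $\Omega$ be the preimage in $\R^d$ of the set of $x$ with $x\in z_{j(x)}+S$.
For fixed $x$, the difference $x-z_{j(x)}$ is uniform in $(R+2)B$.
We can therefore fix an outcome for which $\Omega$ has density
\[ \omega\geq\frac{\vol(S)}{\vol((R+2)B)}\geq\frac12(1+2\sqrt\eta)^{-d}. \]

Suppose $x,x'\in\Omega$ and $x-x'\in K$, so that $|x-x'|\leq2$.
On the torus, $x'$ lies in $z_{j(x)}+(R+2)B$, so $j(x')\leq j(x)$.
By symmetry, $j(x')=j(x)$.
Since $m>2R+2$, the points $x$ and $x'$ lie in the same lift of $z_{j(x)}+S$, and so $x-x'\in S-S$.
By \eqref{eq: cell}, Lemma~\ref{lemma: reduction} applies with $D'=K$ and $D=(1+2\sqrt\eta)B$.
It gives
\[ \lp(K)\geq\frac12(1+2\sqrt\eta)^{-2d}\lp(B)\geq\frac12e^{-4d\sqrt\eta}\lp(B), \]
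and likewise for $\nu$.
The theorem follows because $\vol(K)\geq\vol(B)$ and $d\sqrt\eta=d^{3/4}(10\log d)^{1/4}$.
\end{proof}

It is proven in \cite[Chapter 1]{openai} that $\DLP(B)^{1/d}\to\sqrt{e/(2\pi)}$.
With Theorems~\ref{theorem: ball} and~\ref{theorem: dual}, this gives the exact rate of the gap for our bodies.

\begin{corollary}\label{corollary: gap}
For the bodies $K$ in Theorem~\ref{theorem: dual},
\[ \lim_{d\to\infty}\left(\frac{\DLP(K)}{\DL(K)}\right)^{1/d}=\sqrt{\frac{2e}{\pi}}=2^{0.3955\ldots}. \]
Moreover, $\DT(K)/\DL(K)=e^{o(d)}$ if and only if $\Delta_d=2^{-d+o(d)}$.
\end{corollary}

\section{Nonlattice packings of bodies close to the cube}\label{section: cube}
By Corollary~\ref{corollary: gap}, an exponential gap between $\DT$ and $\DL$ for our nearly spherical bodies would require exponentially denser sphere packings than are known.
Near the cube, dense packings are available.
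We show that they survive the enlargement in Theorem~\ref{theorem: general} if we pass to a suitable nonlinear code in $\Z_m^d$, where $\Z_m=\Z/m\Z$.

\begin{theorem}\label{theorem: cube}
For all sufficiently large $d$, there is a symmetric convex polytope $K\subset\R^d$ with
\[ \DL(K)\leq e^{O(d^{9/10})}\,2^{-d} \qquad\text{and}\qquad \DT(K)\geq e^{-O(d^{9/10})}. \]
\end{theorem}
\begin{proof}
Let $K$ be the body given by Theorem~\ref{theorem: general} for $K_0=[-1/2,1/2]^d$.
The bound on $\DL(K)$ is part of that theorem.
We have $\vol(K)\geq1$ and
\[ K-K=[-1,1]^d+Q,\qquad Q=\conv\{\pm v_1,\dots,\pm v_{d^2}\}\subseteq[-1,1]^d. \]
It suffices to find a set of density $e^{-O(d^{9/10})}$ that is admissible for $K-K$.

Let $m=2\lceil d^{1/10}\rceil$ and $a=1+1/m$.
Suppose $y\in\Z^d$ and $ay\in K-K$.
Each coordinate of $ay$ has absolute value at most 2, so $y\in\{-1,0,1\}^d$.
If $y$ has $w$ nonzero coordinates, then
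\[ aw=\langle ay,y\rangle\leq h_{K-K}(y)=w+h_Q(y), \]
which rearranges to
\begin{equation}\label{eq: weight}
w\leq m\,h_Q(y).
\end{equation}

Let $F$ be the set of $x\in\Z^d$ with $|x_j|\leq m/2-1$ for all $j$, so that $|F|=(m-1)^d$.
Put $\tau=m\sqrt{2d\log d}$.
For uniform $x\in F$, the inner product $\langle x,v_i\rangle$ is a sum of $d$ independent mean-zero variables in $[-m/2,m/2]$.
By Hoeffding's inequality, its absolute value exceeds $\tau$ with probability at most $2e^{-2\tau^2/(dm^2)}=2d^{-4}$.
A union bound over $i$ shows that
\[ F_0=\{x\in F:h_Q(x)\leq\tau\} \]
contains at least half of the points of $F$.

Join two distinct points $x,x'\in F_0$ by an edge if $a(x-x')\in K-K$.
Since $h_Q(x-x')\leq2\tau$, the inequality \eqref{eq: weight} shows that $x-x'$ is then a vector in $\{-1,0,1\}^d$ with at most $2m\tau$ nonzero coordinates.
There are at most $(2d+1)^{2m\tau}$ such vectors, including zero.
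Choosing vertices greedily, we obtain an independent set $\mathcal C\subseteq F_0$ with
\[ |\mathcal C|\geq\frac12(m-1)^d(2d+1)^{-2m\tau}. \]

Let $X=a(\mathcal C+m\Z^d)$.
Two points in different translates of $F$ by $m\Z^d$ differ by at least 2 in some coordinate, so their difference $y$ cannot satisfy $ay\in K-K$.
Two distinct points in the same translate of $\mathcal C$ cannot do so either, because $\mathcal C$ is independent.
Thus $X$ is admissible for $K-K$.
Its density is
\[ \frac{|\mathcal C|}{(am)^d}\geq\frac12\left(\frac{m-1}{m+1}\right)^d(2d+1)^{-2m\tau}=e^{-O(d^{9/10})}, \]
since $d/m=O(d^{9/10})$ and $m\tau\log(2d+1)=O(d^{7/10}(\log d)^{3/2})$.
\end{proof}

The ratio $\DT(K)/\DL(K)$ is at most $2^d$ by \eqref{eq: classical}, so we obtain the following.

\begin{corollary}\label{corollary: ratio}
The supremum of $\DT(K)/\DL(K)$ over convex bodies $K\subset\R^d$ is $2^{d-O(d^{9/10})}$.
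The same holds for the supremum over symmetric convex bodies.
\end{corollary}

For the polytopes in Theorem~\ref{theorem: cube}, every upper bound valid for all translative packings, including the Cohn-Elkies bound, exceeds the lattice packing density by a factor of $2^{d-o(d)}$.
A periodic packing made of $n$ cosets of a lattice has density at most $n\DL(K)$, so any periodic packing of these polytopes within $e^{o(d)}$ of optimal needs at least $2^{d-o(d)}$ cosets.
This contrasts with the theorem of Venkov and McMullen \cite{mcmullen} that a convex body which tiles by translations also tiles by a lattice.

\section{Conclusion and open problems}\label{section: conclusion}
No construction that applies to all symmetric convex bodies can improve the Minkowski-Hlawka theorem for lattice packings by an exponential factor.
By Theorem~\ref{theorem: ball}, this remains true if the construction is only required to handle bodies that agree with the ball up to a vanishing fraction of their volume.
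Our bodies are not close to the ball in the Hausdorff metric, however, and our results give no new upper bound on $\DL(B)$ or $\Delta_d$.

The subexponential factor is not determined.
By Schmidt's theorem \cite{schmidt} and Theorem~\ref{theorem: ball}, for large $d$ the infimum of $2^d\DL(K)$ over symmetric bodies lies between a constant multiple of $d$ and $e^{4\sqrt{d\log d}}$.
Theorem~\ref{theorem: sampling} loses only a polynomial factor, and the rest is lost in taking the convex hull of the sample.
We do not know whether the infimum is polynomial in $d$.
It would also be interesting to find explicit bodies with $\DL(K)=2^{-d+o(d)}$.

The corresponding question for translative packings remains open: the infimum of $\DT(K)$ over symmetric bodies lies between $2^{-d}$ and $\Delta_d$.
Theorem~\ref{theorem: cube} shows that Theorem~\ref{theorem: sampling} has no analog for arbitrary admissible sets.
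By Corollary~\ref{corollary: gap}, proving the rate $2^{-d+o(d)}$ for translative packings of our nearly spherical bodies is equivalent to proving it for sphere packings.

\begin{thebibliography}{99}

\bibitem{agz}
E.~B. Abuya, N.~Gargava, and Y.~Zhao, \emph{Stochastically evolving ellipsoids with symmetries}, preprint, 2026, arXiv:2606.05105.

\bibitem{agm}
S.~Artstein-Avidan, A.~Giannopoulos, and V.~D. Milman, \emph{Asymptotic geometric analysis, Part I}, American Mathematical Society, 2015.

\bibitem{ballpajor}
K.~Ball and A.~Pajor, \emph{Convex bodies with few faces}, Proc. Amer. Math. Soc. \textbf{110} (1990), 225--231.

\bibitem{behw}
A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth, \emph{Learnability and the Vapnik-Chervonenkis dimension}, J. ACM \textbf{36} (1989), 929--965.

\bibitem{butler}
G.~J. Butler, \emph{Simultaneous packing and covering in Euclidean space}, Proc. London Math. Soc. (3) \textbf{25} (1972), 721--735.

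\bibitem{ccggp}
M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha, and S.~Plotkin, \emph{Approximating a finite metric by a small number of tree metrics}, Proc. 39th IEEE Symposium on Foundations of Computer Science, 1998, 379--388.

\bibitem{cohnelkies}
H.~Cohn and N.~Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. (2) \textbf{157} (2003), 689--714.

\bibitem{cohnkumar}
H.~Cohn and A.~Kumar, \emph{Universally optimal distribution of points on spheres}, J. Amer. Math. Soc. \textbf{20} (2007), 99--148.

\bibitem{ckmrv}
H.~Cohn, A.~Kumar, S.~D. Miller, D.~Radchenko, and M.~Viazovska, \emph{The sphere packing problem in dimension 24}, Ann. of Math. (2) \textbf{185} (2017), 1017--1033.

\bibitem{cdls}
H.~Cohn, D.~de Laat, and A.~Salmon, \emph{Three-point bounds for sphere packing}, preprint, 2022, arXiv:2206.15373.

\bibitem{cohntriantafillou}
H.~Cohn and N.~Triantafillou, \emph{Dual linear programming bounds for sphere packing via modular forms}, Math. Comp. \textbf{91} (2022), 491--508.

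\bibitem{ggs}
N.~Gargava, M.~Gr\"obner, and M.~Simkin, \emph{A cyclotomic gluing construction for lattice sphere packings}, preprint, 2026, arXiv:2610.12619.

\bibitem{gluskin}
E.~D. Gluskin, \emph{Diameter of the Minkowski compactum is approximately equal to $n$}, Funct. Anal. Appl. \textbf{15} (1981), 57--58.

\bibitem{gruber}
P.~M. Gruber, \emph{Convex and discrete geometry}, Springer, 2007.

\bibitem{hlawka}
E.~Hlawka, \emph{Zur Geometrie der Zahlen}, Math. Z. \textbf{49} (1943), 285--312.

\bibitem{kl}
G.~A. Kabatiansky and V.~I. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problems Inform. Transmission \textbf{14} (1978), 1--17.

\bibitem{kallus}
Y.~Kallus, \emph{The 3-ball is a local pessimum for packing}, Adv. Math. \textbf{264} (2014), 355--370.

\bibitem{klartag}
B.~Klartag, \emph{Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid}, 2025, arXiv:2504.05042.

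\bibitem{li}
R.~Li, \emph{Dual linear programming bounds for sphere packing via discrete reductions}, 2022, arXiv:2206.09876.

\bibitem{mcmullen}
P.~McMullen, \emph{Convex bodies which tile space by translation}, Mathematika \textbf{27} (1980), 113--121.

\bibitem{naszodi}
M.~Nasz\'odi, \emph{A spiky ball}, Mathematika \textbf{62} (2016), 630--636.

\bibitem{openai}
OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, 2026.

\bibitem{maurey}
G.~Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B.~Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp.~V, \'Ecole Polytechnique, 1981.

\bibitem{pisier}
G.~Pisier, \emph{The volume of convex bodies and Banach space geometry}, Cambridge University Press, 1989.

\bibitem{rogers}
C.~A. Rogers, \emph{Packing and covering}, Cambridge University Press, 1964.

\bibitem{rogersshephard}
C.~A. Rogers and G.~C. Shephard, \emph{The difference body of a convex body}, Arch. Math. \textbf{8} (1957), 220--233.

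\bibitem{schmidt}
W.~M. Schmidt, \emph{On the Minkowski-Hlawka theorem}, Illinois J. Math. \textbf{7} (1963), 18--23.

\bibitem{sidak}
Z.~\v{S}id\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. \textbf{62} (1967), 626--633.

\bibitem{vgt}
C.~Vanoni, A.~Guo, and S.~Torquato, \emph{Analysis of conjectural improvements to Minkowski's lower bound on the sphere packing density}, preprint, 2026, arXiv:2608.00920.

\bibitem{viazovska}
M.~S. Viazovska, \emph{The sphere packing problem in dimension 8}, Ann. of Math. (2) \textbf{185} (2017), 991--1015.

\bibitem{zubrilina}
N.~Zubrilina, \emph{Improved lattice-packing bounds in small dimensions}, preprint, 2026, arXiv:2610.35830.

\end{thebibliography}

\end{document}
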